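# Counting rational points near analytic plane curves at and below the critical distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(Q,\delta)$ count the points $(a/q,b/q)$ with $q\le Q$ that lie within $\delta/q$ of an analytic plane arc of non-vanishing curvature. Its asymptotic is known for $\delta>Q^{-1+\varepsilon}$, and conics show that the exponent $-1$ cannot be lowered in general. For every arc other than a conic, we find the asymptotic at the critical distance $\delta=\kappa/Q$. Besides the volume, it has one term for each rational point on the arc and one for each rational tangent. After the points on lines of small height are removed, we obtain a power saving, and hence an asymptotic formula down to $\delta=Q^{-1-c}$. The proof applies the effective equidistribution theorem of Lindenstrauss, Mohammadi, Wang and Yang to the osculating conics of the arc.

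## 1. Introduction

Let $f$ be a real analytic function on an open interval $U$, and let $I\subset U$ be a compact interval of positive length. For $v=(q,a,b)$ with $q>0$ and $a/q\in U$, put
$$\Delta(v):=b-qf(a/q).$$
Define
$$\Omega(Q,\delta):=\{v\in\mathbb Z^3 : 1\le q\le Q,\ a/q\in I,\ |\Delta(v)|<\delta\},\qquad N(Q,\delta):=|\Omega(Q,\delta)|.$$
The corresponding region in $\mathbb R^3$ has volume $|I|\delta Q^2$. One would like to know how small $\delta$ can be before this volume stops predicting $N(Q,\delta)$. The problem underlies metric Diophantine approximation on curves, Elkies' search for near solutions of ternary equations [Elk00], and Mazur's questions on near misses [Maz04].

A rational line has far too many rational points, so some curvature is needed.

**Condition 1.1.** The function $f''$ has no zero on $U$.

Under this condition, upper bounds were proved by Huxley [Hux94] and Vaughan–Velani [VV06]. Lower bounds of order $\delta Q^2$, for $\delta Q$ large, are due to Beresnevich–Dickinson–Velani [BDV07] and Beresnevich–Zorin [BZ10]. Huang [Hua15] found the asymptotic, assuming much less than analyticity.

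**Theorem 1.1** (Huang). *Assume Condition 1.1. For $0<\delta\le1/2$ and $\varepsilon>0$,*
$$N(Q,\delta)=|I|\delta Q^2+O_\varepsilon\big(\delta^{1/2}\log(1/\delta)\,Q^{3/2}+Q^{1+\varepsilon}\big).$$
*In particular $N(Q,\delta)\ll_\varepsilon\delta Q^2+Q^{1+\varepsilon}$.*

This is an asymptotic formula for $\delta>Q^{-1+\varepsilon}$. Curvature alone cannot lower the exponent, because the parabola $y=x^2$ carries $\gg Q$ rational points of denominator at most $Q$.

For a conic, the case $\delta=\kappa/Q$ is the quantitative Oppenheim problem in signature $(2,1)$. Eskin, Margulis and Mozes [EMM98] showed that the expected asymptotic can fail there even for irrational forms. Kim [Kim24] proved an asymptotic under a Diophantine condition, and Lindenstrauss, Mohammadi, Wang and Yang [LMWY25] obtained a power saving.

We treat all the remaining analytic arcs.

**Condition 1.2.** The graph of $f$ is not contained in a conic.

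No Diophantine condition will be imposed. To our knowledge, no asymptotic formula with $\delta Q$ bounded was known for any arc satisfying both conditions.

Write a rational line as $\xi_1+\xi_2x+\xi_3y=0$ with $\xi\in\mathbb Z^3$ primitive, and call $\|\xi\|$ its *height*. Let $\mathcal P$ be the set of rational points on the graph over $I$, and let $q_P$ be the least common denominator of the coordinates of $P\in\mathcal P$. Let $\mathcal T$ be the set of rational lines $\ell$ tangent to the graph at a point with abscissa $x_\ell\in I$. For $\ell\in\mathcal T$ and $\kappa>0$, set $\theta_\ell:=|\xi_3|^{-1}\sqrt{2\kappa/|f''(x_\ell)|}$ and
$$E_\ell(\kappa):=\begin{cases}\dfrac43\,\theta_\ell&\text{if }x_\ell\notin\mathbb Q,\\[3mm] \dfrac2{q_P}\displaystyle\sum_{j\ge1}\Big(1-\frac{j^2}{q_P^2\theta_\ell^2}\Big)_+&\text{if $\ell$ touches the graph at }P\in\mathcal P.\end{cases}$$
This value is to be halved when $x_\ell$ is an endpoint of $I$.

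Our first theorem settles the critical case.

**Theorem 1.2.** *Assume Conditions 1.1 and 1.2. For every $\kappa>0$,*
$$\lim_{Q\to\infty}\frac{N(Q,\kappa/Q)}{Q}=|I|\kappa+\sum_{P\in\mathcal P}\frac1{q_P}+\sum_{\ell\in\mathcal T}E_\ell(\kappa),$$
*and both series converge.*

The extra terms come from lines of small height. Let $N_\sigma(Q,\delta)$ count those $v\in\Omega(Q,\delta)$ for which $(a/q,b/q)$ lies on no rational line of height at most $Q^\sigma$.

**Theorem 1.3.** *Assume Conditions 1.1 and 1.2. There are $c,\sigma_0>0$, depending on $f$ and $I$, such that for $0<\sigma\le\sigma_0$ and $0<\delta\le Q^{-1+c\sigma}$,*
$$N_\sigma(Q,\delta)=|I|\delta Q^2+O_\sigma(Q^{1-c\sigma}).$$

Thus the volume predicts $N_\sigma$ for $\delta$ as small as $Q^{-1-c\sigma/2}$. For the unrestricted count we get the following.

**Corollary 1.4.** *Assume Conditions 1.1 and 1.2, and let $0<\delta\le1/2$.*

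1. *We have $N(Q,\delta)\ll\delta Q^2+Q$. Moreover $N(Q,\delta)\sim|I|\delta Q^2$ whenever $\delta Q\to\infty$.*
2. *Suppose that the graph over $U$ lies on an algebraic curve defined over $\mathbb Q$, and has no rational point and no rational tangent. Then there is $c'>0$ such that $N(Q,\delta)=|I|\delta Q^2+O(Q^{1-c'})$ for all $\delta\le Q^{-1+c'}$.*

For a ternary form of degree $n$, the critical distance corresponds to values of size $\|v\|^{n-2}$. We can go below this size.

**Corollary 1.5.** *Let $G$ be an irreducible real ternary form of degree $n\ge3$. Let $\mathcal O\subset\mathbb P^2(\mathbb R)$ be an open set containing a smooth point of $G=0$. Then for some $c'>0$ there are infinitely many primitive $v\in\mathbb Z^3$ with $[v]\in\mathcal O$ and*
$$0<|G(v)|<\|v\|^{n-2-c'}.$$

Some comments on these statements follow.

- For $f(x)=e^x$, the only rational point is $(0,1)$ and the only rational tangent is $y=1+x$. If $0$ is interior to $I$, the limit in Theorem 1.2 is $|I|\kappa+\sum_{j\in\mathbb Z}(1-j^2/(2\kappa))_+$.
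- Corollary 1.4(2) applies to arcs of Selmer's cubic $3x^3+4y^3=5$, because a rational tangent to a smooth cubic over $\mathbb Q$ touches it at a rational point.
- Condition 1.2 cannot be dropped. The examples in [EMM98] give arcs of conics for which $N(Q,\kappa/Q)/Q$ is unbounded.
- We do not compute $c$, and our proof gives no rate in Theorem 1.2. Inflection points and curves of finite smoothness are not treated.

The argument runs as follows. At the critical distance, the region to be counted is a union of about $Q$ flat boxes of bounded volume. Rescaling each box turns $\mathbb Z^3$ into a unimodular lattice. These are essentially the lattices of Elkies' algorithm [Elk00], and we show that they equidistribute.

As in Shah's work on translates of curves [Sha09], short pieces of this family follow unipotent orbits. Here the unipotent group preserves an osculating conic, so [LMWY25] applies unless that conic is close to a rational one. We show that this is rare by applying the non-divergence estimate of Kleinbock–Margulis [KM98] to the lattice of integral quadratic forms. Condition 1.2 enters at this point, through a Wronskian.

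It remains to control the cusp. The separation of exceptional rational lines and planes follows the treatment of quadratic forms in [EMM05, Kim24, LMWY25]. The use of the dual curve goes back to [Hux94, VV06, Hua15].

### Outline

Section 2 reduces Theorem 1.3 to an equidistribution statement and a cusp estimate. These are proved in Sections 3 and 4 respectively. Section 5 counts the points on lines of small height and derives Theorem 1.2 and the corollaries.

## 2. Counting and the space of lattices

### 2.1. Convention

Conditions 1.1 and 1.2 are assumed throughout. Replacing $f$ by $-f$ if necessary, we take $f''>0$. The letter $J$ denotes a compact subinterval of $U$. Implied constants may depend on $f$, on the intervals, and on fixed exponents such as $\sigma$ and $\varepsilon$.

Let $X=\mathrm{SL}_3(\mathbb R)/\mathrm{SL}_3(\mathbb Z)$ be the space of unimodular lattices, with invariant probability measure $m$. Write $\lambda_1(\Lambda)$ for the length of a shortest non-zero vector, $\Lambda^*$ for the dual lattice, and
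$$\operatorname{ht}(\Lambda):=\max\{1,\lambda_1(\Lambda)^{-1},\lambda_1(\Lambda^*)^{-1}\}.$$
The $C^k$ norms on $X$ are defined by differentiating the left action. We use two standard consequences of Minkowski's second theorem.

- **(L1)** If the points of a lattice $\Lambda\subset\mathbb R^k$ in a symmetric convex body $C$ span $\mathbb R^k$, their number is $\ll_k\operatorname{vol}(C)/\operatorname{covol}(\Lambda)$.
- **(L2)** A lattice $\Lambda\in X$ has $\ll K^3\operatorname{ht}(\Lambda)$ points of norm at most $K$, for $K\ge1$.

### 2.2. The moving frame

Put $P_0(w)=2w_1w_3-w_2^2$ and $H=\mathrm{SO}(P_0)^\circ$. This group contains
$$d_T=\begin{pmatrix}T&&\\&1&\\&&T^{-1}\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r&r^2/2\\&1&r\\&&1\end{pmatrix},$$
and $d_Tu_r=u_{Tr}d_T$.

Let $\gamma(x)=(1,x,f(x))$ and $\rho=\rho(x)=f''(x)^{1/3}$. For $v=(q,a,b)$ set
$$m_1=b-qf(x)-f'(x)(a-qx),\qquad m_2=qx-a,$$
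so that
$$v=q\gamma(x)-m_2\gamma'(x)+m_1(0,0,1).\tag{2.1}$$
Define $g(x)\in\mathrm{SL}_3(\mathbb R)$ and $\Lambda_T(x)\in X$ by
$$g(x)v=(\rho^{-2}m_1,\ \rho m_2,\ \rho q),\qquad\Lambda_T(x)=d_Tg(x)\mathbb Z^3.$$

For $\xi\in\mathbb Z^3$ put $\psi_\xi(x)=\xi\cdot\gamma(x)$. Let $\|v\|_{x,T}$ be the norm of $d_Tg(x)v$, and let $\|\xi\|^*_{x,T}$ be the norm of the vector of $\Lambda_T(x)^*$ corresponding to $\xi$. By (2.1),
$$\|v\|_{x,T}\asymp\max\{T|m_1|,\,|m_2|,\,|q|/T\},\qquad\|\xi\|^*_{x,T}\asymp\max\{T|\psi_\xi(x)|,\,|\psi_\xi'(x)|,\,|\xi_3|/T\}.\tag{2.2}$$

If $q>0$ and $x,a/q\in J$, Taylor's formula gives
$$m_1=\Delta(v)+\frac{f''(x)m_2^2}{2q}+O\Big(\frac{|m_2|^3}{q^2}\Big).$$
In terms of $w=d_Tg(x)v$, this reads
$$\rho^2\Big(w_1-\frac{w_2^2}{2w_3}\Big)=T\Delta(v)+O\Big(\frac{T|qx-a|^3}{q^2}\Big).\tag{2.3}$$

**Lemma 2.1.** *If $1\le L\le T^{1/5}$, $|r|\le L$ and $x,x+r/T\in J$, then*
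$$d_Tg(x+r/T)=\big(1+O(L^5/T)\big)\,u_r\,d_Tg(x).$$

*Proof.* When $x$ is replaced by $x+s$, the coordinate $m_2$ becomes $m_2+sq$, and $m_1$ becomes
$$m_1+\big(f'(x+s)-f'(x)\big)m_2+\big(f(x)-f(x+s)+sf'(x+s)\big)q.$$
The two coefficients are $\rho^3s+O(s^2)$ and $\rho^3s^2/2+O(|s|^3)$. Also $\rho(x+s)=\rho(x)(1+O(|s|))$. Taking $s=r/T$, we obtain
$$d_Tg(x+s)g(x)^{-1}d_T^{-1}=u_r+O(L^3/T).$$
Since $\|u_r^{-1}\|\ll L^2$, the lemma follows. ∎

### 2.3. Two propositions

The first proposition is proved in Section 3.

**Proposition 2.2.** *Given $J$, there are $\beta,c_1\in(0,1)$ and an integer $A\ge1$ such that the following hold for all $T\ge1$.*

1. *For $Z\ge1$, the set $\{x\in J:\operatorname{ht}\Lambda_T(x)>Z\}$ has measure $\ll Z^{-\beta}$.*
2. *Let $S\ge1$, and let $\varphi:J\times X\to\mathbb R$ be $S$-Lipschitz in the first variable. Suppose that each $\varphi(x,\cdot)$ is smooth, is supported in $\{\operatorname{ht}\le S\}$, and has $C^A$ norm at most $S$. Then, uniformly over intervals $J_0\subset J$,*
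$$\int_{J_0}\varphi(x,\Lambda_T(x))\,dx=\int_{J_0}\int_X\varphi\,dm\,dx+O(S^{A+1}T^{-c_1}).$$

We apply it to truncated Siegel transforms. By convolution, choose for $Z\ge1$ a smooth function $\omega_Z:X\to[0,1]$ that equals $1$ on $\{\operatorname{ht}\le Z\}$, vanishes outside $\{\operatorname{ht}\le2Z\}$, and has bounded $C^A$ norm.

Let $K\ge1$. Let $F(x,w)$ be smooth and supported in $\|w\|\ll K$, with derivatives of order $k$ bounded by $O(K^{Ck})$ for $0\le k\le A$, where $C$ is fixed. Put $\widehat F(x,\Lambda)=\sum_{w\in\Lambda\setminus0}F(x,w)$.

By (L2), the function $\omega_Z\widehat F$ satisfies the hypotheses of part (2) with $S\ll(KZ)^{O(1)}$. Siegel's formula gives $\int_X\widehat F\,dm=\int F\,dw$. It also gives $m(\operatorname{ht}>Z)\ll Z^{-3}$, so by (L2) the truncation changes this mean by $O(K^3/Z)$. Hence, for a constant $C'$,
$$\int_{J_0}(\omega_Z\widehat F)(x,\Lambda_T(x))\,dx=\int_{J_0}\int_{\mathbb R^3}F\,dw\,dx+O\big(K^3Z^{-1}+(KZ)^{C'}T^{-c_1}\big).\tag{2.4}$$

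The second proposition, proved in Section 4, concerns short vectors that come from long integer vectors. Define
$$\Xi_{T,Y}(x):=\sum_{\substack{\|v\|>Y\\ \|v\|_{x,T}\le1/Y}}\frac1{\|v\|_{x,T}}+\sum_{\substack{\|\xi\|>Y\\ \|\xi\|^*_{x,T}\le1/Y}}\frac1{\|\xi\|^*_{x,T}},$$
where both sums run over primitive vectors of $\mathbb Z^3$.

**Proposition 2.3.** *Given $J$, there is $c_2\in(0,1/2]$ such that for each fixed $\sigma>0$ and all large $T$, with $Y=T^\sigma$,*
$$\int_J\Xi_{T,Y}(x)\,dx\ll Y^{-c_2}.$$

### 2.4. Deduction of the counting theorem

*Proof of Theorem 1.3, assuming Propositions 2.2 and 2.3.* Fix $J$ containing $I$ in its interior. Let $Q$ be large, and put
$$T=Q,\qquad Y=Q^\sigma,\qquad K=Y^{c_2/3},\qquad Z=Y^{2/\beta},\qquad\kappa=\delta Q.$$
We prove the theorem with $c=c_2/4$, so we may assume $\kappa\le K$. Call $v\in\mathbb Z^3$ *special* if $\xi\cdot v=0$ for some integer vector $\xi$ with $0<\|\xi\|\le Y$, and *ordinary* otherwise. Then $N_\sigma$ counts the ordinary vectors of $\Omega(Q,\delta)$.

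*Step 1, unfolding.* By Theorem 1.1, the vectors with $q\le Q/K$ contribute $O(Q^{1+\varepsilon}/K)$. Let $N'$ count the ordinary vectors with $q>Q/K$.

Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with integral $1$. Then $\int q\chi(qx-a)\,dx=1$ whenever $q>0$. Use the volume-preserving coordinates
$$y=\rho^2\Big(w_1-\frac{w_2^2}{2w_3}\Big),\qquad z=\frac{w_2}\rho,\qquad t=\frac{w_3}\rho.$$
For $w=d_Qg(x)v$ we have $t=q/Q$ and $z=qx-a$. If $t\gg1/K$ and $|z|\le1$, then $y=Q\Delta(v)+O(K^2/Q)$ by (2.3).

Consider the function
$$t\,\chi(z)\,\mathbf 1_{1/K<t\le1}\,\mathbf 1_{|y|<\kappa}.$$
Replace $\kappa$ by $\kappa\pm K^{-2}$, and smooth both indicator functions at scale $K^{-2}$, from above or from below according to the sign. This gives non-negative functions $F^\pm$ to which (2.4) applies, with
$$\int F^\pm\,dw=\kappa+O(1/K).$$
When $\kappa\ll K^{-2}$, the function $F^-$ may be zero.

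Let $\Sigma^\pm(x)$ be the sum of $F^\pm(x,d_Qg(x)v)$ over ordinary $v$. Let $I^\pm$ be $I$ enlarged or shrunk by $K/Q$ at each end. For small $\sigma$, the margin $K^{-2}$ absorbs the error $O(K^2/Q)$. Therefore
$$Q\int_{I^-}\Sigma^-\le N'\le Q\int_{I^+}\Sigma^+.\tag{2.5}$$

*Step 2, the compact part.* Suppose that $F^\pm(x,d_Qg(x)v)\ne0$ and $\xi\cdot v=0$ with $\xi\neq0$. Then (2.1) gives $|\psi_\xi(x)|\ll\|\xi\|K/Q$.

For a given $\xi$, this confines $x$ to a set of measure $O((K/Q)^{1/2})$. Indeed, $\psi_\xi''=\xi_3f''$, which settles the case $|\xi_3|\gg\|\xi\|$. Otherwise one of $|\psi'_\xi|$ and $|\psi_\xi|$ is $\gg\|\xi\|$ throughout $J$.

By (L2), special vectors therefore contribute $O(Y^3(K/Q)^{1/2}K^3Z)$ to the left side of (2.4). If $\sigma_0$ is small enough, this and both error terms in (2.4) are $O(1/K)$. Thus
$$\int_{I^\pm}\omega_Z(\Lambda_Q(x))\,\Sigma^\pm(x)\,dx=|I|\kappa+O(1/K).\tag{2.6}$$

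*Step 3, the cusp.* Fix $x$, and consider the ordinary vectors contributing to $\Sigma^\pm(x)$. Their images lie in a ball of radius $O(K)$. We apply (L1) in their span.

- If they span $\mathbb R^3$, there are $O(K^3)$ of them.
- If they span a plane $\xi^\perp$ with $\xi$ primitive, then $\|\xi\|>Y$. The image of $\xi^\perp\cap\mathbb Z^3$ has covolume $\|\xi\|^*_{x,Q}$, so there are $O(K^2/\|\xi\|^*_{x,Q})$ of them.
- If they are multiples of one primitive vector $v=(q,a,b)$, then $\|v\|>Y$, since $v$ is orthogonal to $(a,-q,0)$. There are $O(K/\|v\|_{x,Q})$ of them.

In all cases $\Sigma^\pm\ll K^3Y+K^2\Xi_{Q,Y}$. By Propositions 2.2(1) and 2.3,
$$\int_J\big(1-\omega_Z(\Lambda_Q(x))\big)\Sigma^\pm(x)\,dx\ll K^3YZ^{-\beta}+K^2Y^{-c_2}\ll1/K.$$
Together with (2.5) and (2.6), this gives $N_\sigma=|I|\kappa Q+O(Q^{1+\varepsilon}/K)$. Take $\varepsilon=c_2\sigma/12$. ∎

## 3. Equidistribution of the frames

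### 3.1. Translates of unipotent orbits

Our main input is the equidistribution theorem of [LMWY25] for the pair $(\mathrm{SL}_3(\mathbb R),H)$. Distances on $X$ come from a right-invariant Riemannian metric on $\mathrm{SL}_3(\mathbb R)$.

**Theorem 3.1** (Lindenstrauss–Mohammadi–Wang–Yang). *There is an integer $A\ge2$ with the following property. For every compact $\mathcal K\subset X$ there is $R_0$ such that, if $\Lambda\in\mathcal K$, $R\ge R_0$ and $L\ge R^A$, then at least one of the following holds.*

1. *For every $S\ge1$ and every smooth $\varphi$ supported in $\{\operatorname{ht}\le S\}$,*
$$\Big|\int_0^1\varphi(d_Lu_r\Lambda)\,dr-\int_X\varphi\,dm\Big|\ll S^A\|\varphi\|_{C^A}R^{-1/A}.$$
2. *The lattice $\Lambda$ is within distance $R^AL^{-1/A}$ of a periodic $H$-orbit of volume at most $R$.*

This is a weakened form of their statement, which has a Sobolev norm in (1) and a sharper distance in (2).

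If $Hg_1\mathbb Z^3$ is periodic, then $\lambda P_0\circ g_1$ is a primitive integral form for some $\lambda\ne0$. Its determinant $\lambda^3$ is bounded by a constant times a fixed power of the volume of the orbit; see [EMV09, §17]. After enlarging $A$ and $R_0$, we may therefore replace (2), for $\Lambda=g_0\mathbb Z^3$, by the following.

**(2′)** *There are a non-zero integral quadratic form $P$ and a real number $\lambda$ with*
$$|\lambda|\le R^A,\qquad\|P\circ g_0^{-1}-\lambda P_0\|\le R^AL^{-1/A}.$$

### 3.2. Non-divergence

A function $\phi$ is *$(C,\beta)$-good* on an interval if, for every subinterval $B$ and every $\varepsilon>0$,
$$\big|\{x\in B:|\phi(x)|<\varepsilon\sup\nolimits_B|\phi|\}\big|\le C\varepsilon^\beta|B|.$$
Polynomials of degree at most $2$ are $(C,1/2)$-good. The members of a fixed finite-dimensional space of analytic functions are good near any given point, with uniform constants. The norm of a vector of good functions is good. These facts are in [KM98, §3], and the next result is [KM98, Theorem 5.2].

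**Theorem 3.2** (Kleinbock–Margulis). *Let $B$ be an interval, and let $\widetilde B$ be the concentric interval $3^k$ times as long. Let $h:\widetilde B\to\mathrm{GL}_k(\mathbb R)$ be continuous, and let $0<\varrho\le1/k$. Suppose that for every non-zero $\mathbf v=v_1\wedge\dots\wedge v_j$ with $v_i\in\mathbb Z^k$, the function $\|h(x)\mathbf v\|$ is $(C,\beta)$-good on $\widetilde B$ and has supremum at least $\varrho$ on $B$. Then, for $0<\varepsilon\le\varrho$,*
$$\big|\{x\in B:\lambda_1(h(x)\mathbb Z^k)<\varepsilon\}\big|\ll_{k,C,\beta}(\varepsilon/\varrho)^\beta|B|.$$

Suppose that $h$ is a constant diagonal matrix times a fixed analytic map on $U$. Then the goodness hypothesis holds uniformly in the diagonal matrix, on finitely many small intervals $B$ covering $J$. Only the supremum needs to be checked.

*Proof of Proposition 2.2(1).* For $v\ne0$, the function $m_1$ does not vanish identically on $B$, since $m_1'(x)=f''(x)(qx-a)$. For $\xi\ne0$, neither does $\psi_\xi$. By (2.2) and the equivalence of norms on $\mathbb R^3$,
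$$\sup_B\|v\|_{x,T}\gg\|v\|,\qquad\sup_B\|\xi\|^*_{x,T}\gg\|\xi\|.$$
The second exterior power is the dual representation, and the determinant is $1$. So Theorem 3.2 applies with $\varrho\gg1$, both to $\Lambda_T(x)$ and to its dual. ∎

We also need a contraction inequality of the kind used in [EMM98].

**Lemma 3.3.** *For $0<s<1/2$, $M\ge1$ and $\Lambda\in X$,*
$$\int_0^1\operatorname{ht}(d_Mu_r\Lambda)^s\,dr\ll_s\max\{1,\operatorname{ht}(\Lambda)/M\}^s.$$

*Proof.* The first coordinate of $d_Mu_rw$ is $M(w_1+rw_2+r^2w_3/2)$. Hence $\sup_{0\le r\le1}\|d_Mu_rw\|\gg M\|w\|$, and the same holds in the dual representation.

Apply Theorem 3.2 to the lattice and its dual, with $\beta=1/2$ and $\varrho\asymp\min\{1,M/\operatorname{ht}(\Lambda)\}$. For $t\ge1$, the set where $\operatorname{ht}(d_Mu_r\Lambda)>t/\varrho$ has measure $O(t^{-1/2})$. Now integrate in $t$. ∎

### 3.3. Avoiding rational conics

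The next lemma takes the place of a Diophantine condition.

**Lemma 3.4.** *There is $\beta'>0$ with the following property. Let $W\ge1$ and $1/T\le\varepsilon\le1$. Consider the $x\in J$ for which some non-zero integral quadratic form $P$ and some $|\lambda|\le W$ satisfy*
$$\|P\circ(d_Tg(x))^{-1}-\lambda P_0\|\le\varepsilon.\tag{3.1}$$
*They form a set of measure $\ll(W\varepsilon^{5/6})^{\beta'}$.*

*Proof.* Identify integral ternary quadratic forms with $\mathbb Z^6$. Put $\Phi_P(x)=P(\gamma(x))$ and $\vartheta=\varepsilon^{1/6}$, and define
$$h(x)P:=\Big(\big(\vartheta^{-1}T^{2-j}\Phi_P^{(j)}(x)\big)_{0\le j\le4},\ \vartheta^5P(\gamma'(x))\Big)\in\mathbb R^6.$$

*Step 1, the determinant.* The six scaling factors have product $1$, so $\det h(x)$ does not depend on $T$ or $\vartheta$. We check that it never vanishes.

Suppose $h(x)P=0$ for a real form $P$. Let $b_{ij}$ be the value of the associated bilinear form at $(\gamma^{(i)}(x),\gamma^{(j)}(x))$. The six equations are
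$$b_{00}=b_{01}=b_{02}+b_{11}=b_{03}+3b_{12}=b_{04}+4b_{13}+3b_{22}=b_{11}=0.$$
The vectors $\gamma'''$ and $\gamma''''$ are multiples of $\gamma''$. So we find successively that $b_{02}$, $b_{12}$ and $b_{22}$ vanish. As $\gamma,\gamma',\gamma''$ form a basis, $P=0$. Thus $|\det h(x)|\asymp1$.

*Step 2, the other exterior powers.* Let $P_1,\dots,P_k$ be independent integral forms, with $k\le5$. One coordinate of $h(x)(P_1\wedge\dots\wedge P_k)$ is
$$\vartheta^{-k}\,T^{k(5-k)/2}\,\operatorname{Wr}(\Phi_{P_1},\dots,\Phi_{P_k})(x),$$
where $\operatorname{Wr}$ denotes the Wronskian. The factor in front is at least $1$.

By Condition 1.2, the map $P\mapsto\Phi_P$ is injective on real forms. The Wronskian of independent analytic functions does not vanish identically on any interval $B$. Compactness of the Grassmannian then gives
$$\sup_B|\operatorname{Wr}(\Phi_{P_1},\dots,\Phi_{P_k})|\gg_B\|P_1\wedge\dots\wedge P_k\|\ge1.$$
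So Theorem 3.2 applies to $h$ with $\varrho\gg1$, uniformly in $T$ and $\vartheta$.

*Step 3, a short vector.* From the definition of $g$,
$$d_Tg(x)\gamma(x+r/T)=\frac\rho T\Big(\frac{r^2}2+e(r),\,-r,\,1\Big),\qquad d_Tg(x)\gamma'(x)=(0,-\rho,0),$$
where $e^{(j)}(0)=O(1/T)$ for $0\le j\le4$. Note that $P_0(r^2/2+e,-r,1)=2e$.

Assume (3.1), and differentiate $T^2\Phi_P(x+r/T)$ at $r=0$. This gives
$$T^{2-j}\Phi_P^{(j)}(x)\ll\varepsilon+W/T\ll W\varepsilon\qquad(0\le j\le4).$$
Also $P(\gamma'(x))\ll W$. Hence $\|h(x)P\|\ll W\varepsilon^{5/6}$, and Theorem 3.2 gives the bound. ∎

### 3.4. Proof of Proposition 2.2(2)

Theorem 3.1 requires a starting point in a fixed compact set. We reach one by a stopping time.

Let $M$ be a large integer, to be fixed in Step 1. We may assume that $T$ is large in terms of $M$. Put
$$n=\Big\lfloor\frac{\log T}{20\log M}\Big\rfloor,\qquad L_j=M^{2n-j},\qquad T_j=T/L_j\qquad(0\le j\le n).$$
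Then $M^n\le L_j\le T^{1/10}$.

Cut $J_0$ into intervals of length $1/T_0$, discarding a remainder of length at most $1/T_0$. Subdivide these intervals repeatedly into $M$ equal parts. To an interval $B=[x_B,x_B+1/T_j)$ of generation $j$, attach the lattice $\Lambda_B=\Lambda_{T_j}(x_B)$.

*Step 1, returning to a compact set.* Fix $0<s<\min\{\beta,1/2\}$. Let $B'$ be the child of $B$ containing $x_B+r/T_j$, where $0\le r<1$. Two applications of Lemma 2.1 give
$$\operatorname{ht}(\Lambda_{B'})\asymp\operatorname{ht}\big(\Lambda_{T_{j+1}}(x_B+r/T_j)\big)\asymp\operatorname{ht}(d_Mu_r\Lambda_B),$$
with constants independent of $M$. By Lemma 3.3, we can fix $M$ with the following property: if $\operatorname{ht}(\Lambda_B)>M$, the mean of $\operatorname{ht}(\Lambda_{B'})^s$ over the children is at most $\frac12\operatorname{ht}(\Lambda_B)^s$.

Stop subdividing $B$ as soon as $\operatorname{ht}(\Lambda_B)\le M$. By part (1) and Lemma 2.1, the sum of $|B|\operatorname{ht}(\Lambda_B)^s$ over generation $0$ is $O(1)$. The same sum over the unstopped intervals at least halves in each generation. Hence the stopped intervals of generations $0,\dots,n$ cover $J_0$ up to measure $O(2^{-n}+1/T_0)$.

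*Step 2, discarding the exceptional intervals.* Put $R=M^{n/(4A^2)}$. For a stopped interval $B$ of generation $j$, apply Theorem 3.1 to $\Lambda_B$, with $L=L_j$ and $\mathcal K=\{\operatorname{ht}\le M\}$.

Suppose that (2′) holds. Since $u_r$ preserves $P_0$, Lemma 2.1 shows that (3.1) holds at scale $T_j$ for every $x\in B$, with
$$W=R^A,\qquad\varepsilon\asymp R^AM^{-n/A}.$$
Here $W\varepsilon^{5/6}\ll M^{-n/(3A)}$. By Lemma 3.4, such intervals have total length $O((n+1)M^{-n\beta'/(3A)})$.

*Step 3, the remaining intervals.* For every other stopped interval, Lemma 2.1 and alternative (1) give
$$\begin{aligned}\frac1{|B|}\int_B\varphi(x,\Lambda_T(x))\,dx&=\int_0^1\varphi(x_B,d_{L_j}u_r\Lambda_B)\,dr+O(ST^{-1/2})\\&=\frac1{|B|}\int_B\int_X\varphi\,dm\,dx+O\big(ST^{-1/2}+S^{A+1}R^{-1/A}\big).\end{aligned}$$
Sum over $B$, and bound $\varphi$ by $S$ on the discarded set. As $n\asymp\log T$, the total error is $O(S^{A+1}T^{-c_1})$ for some $c_1>0$. ∎

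## 4. The cusp

### 4.1. Short vectors and the dual curve

Let $f^*$ be the Legendre transform of $f$, defined on $f'(U)$ by $f^*(f'(x))=xf'(x)-f(x)$. It is analytic and has positive second derivative. It satisfies Condition 1.2, because $f^{**}=f$ and the dual of a smooth conic is a conic. So the results of Section 3 also apply to $f^*$.

Write $\Delta^*$ for the function $\Delta$ attached to $f^*$, and put $\xi^\vee=(\xi_3,-\xi_2,\xi_1)$. If $\xi_3>0$ and $\psi_\xi'(x_0)=0$, then $f'(x_0)=-\xi_2/\xi_3$ and
$$\Delta^*(\xi^\vee)=\psi_\xi(x_0).\tag{4.1}$$

**Lemma 4.1.** *Let $J'\subset U$ be a compact interval containing $J$ in its interior. There is $\tau_0>0$ such that the following holds for $\tau\le\tau_0$ and $T\ge1$. If $v\in\mathbb Z^3\setminus0$ satisfies $\|v\|_{x,T}\le\tau$ for some $x\in J$, then, after a change of sign,*
$$1\le q\ll T,\quad\|v\|\asymp q,\quad a/q\in J',\quad|\Delta(v)|\ll\frac{\tau^2}q,\quad\int_J\frac{dx}{\|v\|_{x,T}}\ll\frac1q.$$
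*The same holds for $\|\xi\|^*_{x,T}$, with $\xi^\vee$, $\Delta^*$ and $f'(J')$ in place of $v$, $\Delta$ and $J'$.*

*Proof.* By (2.2), we have $m_1\ll\tau/T$, $m_2\ll\tau$ and $q\ll\tau T$. If $q=0$, these force $a=b=0$. So we may take $q\ge1$. Then $a/q\in J'$, $\|v\|\asymp q$, and
$$\Delta(v)\ll|m_1|+m_2^2/q\ll\tau^2/q.$$

Since $m_1'(x)=qf''(x)(x-a/q)$, the set where $\|v\|_{x,T}\le t$ has measure $O((t/(qT))^{1/2})$. It is empty unless $t\gg q/T$. Therefore, for some constant $c_0>0$,
$$\int_J\frac{dx}{\|v\|_{x,T}}\ll\int_{c_0q/T}^\infty\Big(\frac t{qT}\Big)^{1/2}\frac{dt}{t^2}\ll\frac1q.$$

In the dual case, (2.2) similarly gives $1\le\xi_3\ll\tau T$ after a change of sign. As $\psi_\xi''=\xi_3f''$, there is a critical point $x_0\in J'$, and
$$\psi_\xi(x_0)\ll|\psi_\xi(x)|+\psi_\xi'(x)^2/\xi_3\ll\tau^2/\xi_3.$$
Now use (4.1). The set where $T|\psi_\xi|\ll t$ has measure $O((t/(\xi_3T))^{1/2})$, so the integral is bounded as before. ∎

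Sum the dual estimate with $\tau=\tau_0$ over dyadic ranges of $\xi_3$, and use Theorem 1.1 for $f^*$. This gives
$$\int_J\frac{dx}{\lambda_1(\Lambda_T(x)^*)}\ll_\varepsilon T^\varepsilon.\tag{4.2}$$

### 4.2. Primitive points below the critical distance

**Proposition 4.2.** *Given $J$, there is $c_2\in(0,1/2]$ with the following property. For $D\ge1$ and $0<\eta\le1$, the number of primitive $v$ with*
$$D/2<q\le D,\qquad a/q\in J,\qquad|\Delta(v)|\le\eta/D$$
*is $\ll_\varepsilon D^{1-c_2}+\eta^{1/2}D^{1+\varepsilon}$.*

*Proof.* By monotonicity in $\eta$, it is enough to prove the bound $\eta^{1/2}D^{1+\varepsilon}$ for $\eta\ge D^{-\nu}$, with some fixed small $\nu>0$. We may take $D$ large.

Let $v$ be one of the vectors counted, and let $|x-a/q|\le1/D$. By (2.3), the vector $d_Dg(x)v$ lies in
$$\mathcal C_\eta:=\Big\{w:\ C^{-1}\le w_3\le C,\ |w_2|\le C,\ \Big|w_1-\frac{w_2^2}{2w_3}\Big|\le C\eta\Big\}$$
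for a constant $C$. Let $p(\Lambda)$ be the number of primitive vectors of $\Lambda$ in $\mathcal C_\eta$. With $J'$ slightly larger than $J$, our count is at most $D\int_{J'}p(\Lambda_D(x))\,dx$.

**Claim.** $p(\Lambda)\ll1+\eta^{1/2}/\lambda_1(\Lambda^*)$.

If the vectors counted by $p(\Lambda)$ span $\mathbb R^3$, use (L1). If they span a line, then $p(\Lambda)=1$.

Otherwise they span a plane $\zeta^\perp$, with $\zeta\in\Lambda^*$ primitive. Each of them has the form $w_3(s^2/2,s,1)+O(\eta)$ with $s$ bounded, so
$$|\zeta\cdot(s^2/2,s,1)|\ll\eta\|\zeta\|.$$
This confines $s$ to at most two intervals of length $O(\eta^{1/2})$. Hence the vectors lie in two symmetric convex subsets of $\zeta^\perp$, each of area $O(\eta^{1/2})$. By (L1), such a set contains $O(1+\eta^{1/2}/\|\zeta\|)$ primitive vectors. The claim follows.

Next, majorize the indicator function of $\mathcal C_\eta$ by a smooth $F$ of integral $O(\eta)$. Apply (2.4) with $K=\eta^{-1}$ and $Z=\eta^{-4/\beta}$. Together with Proposition 2.2(1), this gives
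$$\big|\{x\in J':p(\Lambda_D(x))\ge1\}\big|\ll\eta+Z^{-\beta}+K^3Z^{-1}+(KZ)^{C'}D^{-c_1}\ll\eta,$$
provided $\nu$ is small. By the claim and (4.2),
$$\int_{J'}p(\Lambda_D(x))\,dx\ll\eta+\eta^{1/2}D^\varepsilon.$$
This is the required bound. ∎

### 4.3. Proof of Proposition 2.3

Take $c_2$ valid in Proposition 4.2 both for $(f,J')$ and for $(f^*,f'(J'))$.

Consider a vector $v$ that occurs in $\Xi_{T,Y}(x)$ for some $x\in J$. By Lemma 4.1, it satisfies $Y\ll q\ll T$ and $|\Delta(v)|\ll Y^{-2}/q$ up to sign, and it contributes $O(1/q)$ to the integral. Proposition 4.2 with $\eta\asymp Y^{-2}$ bounds the total by
$$\sum_{\substack{D\text{ dyadic}\\ Y\ll D\ll T}}\big(D^{-c_2}+Y^{-1}D^\varepsilon\big)\ll Y^{-c_2}+Y^{-1}T^\varepsilon.$$
For $\varepsilon=\sigma/2$ this is $O(Y^{-c_2})$. The sum over $\xi$ is bounded in the same way, using $f^*$. ∎

The proof of Theorem 1.3 is now complete.

## 5. End of the proofs

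### 5.1. Points on lines of small height

Fix $J$ containing $I$ in its interior. Let $Q$ be large, and let
$$0<\sigma\le\min\{\sigma_0,1/100\},\qquad Y=Q^\sigma,\qquad\delta=\kappa/Q\le Q^{-1+c\sigma}.$$
We must count the special vectors of $\Omega=\Omega(Q,\delta)$. Two kinds of primitive integer vectors matter.

- A *close point* is a primitive $v$ with $q\ge1$, $a/q\in I$, $\|v\|\le Y^4$ and $|\Delta(v)|\le Q^{-1/2}$.
- A *close line* is a primitive $\xi$ with $\xi_3\ge1$ and $\|\xi\|\le Y$, such that $\psi_\xi$ has a critical point $x_0\in J$ with $|\psi_\xi(x_0)|\le Q^{-1/2}$.

Apply Proposition 4.2 to $f$ and $f^*$ with $\eta=D^{-2}$, using (4.1). Uniformly in $Q$ and in $D_0\ge1$, we get
$$\sum_{\substack{v\text{ close}\\ q\ge D_0}}\frac1q+\sum_{\substack{\xi\text{ close}\\ \xi_3\ge D_0}}\frac1{\xi_3}\ll D_0^{-c_2}.\tag{5.1}$$
Each element of $\mathcal P$ or $\mathcal T$ is close once $Q$ is large. Since $E_\ell(\kappa)\le\frac43\theta_\ell$, both series in Theorem 1.2 converge.

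**Lemma 5.1.** *Apart from $O(Q/Y)$ exceptions, the special vectors of $\Omega$ are covered by*

1. *at most $Q/q$ multiples of each close point $(q,a,b)$;*
2. *$O(\kappa^{1/2}Q/\xi_3)$ vectors in $\xi^\perp$ for each close line $\xi$.*

*Proof.* If the primitive part of $v\in\Omega$ has norm at most $Y^4$, it is a close point, and $v$ falls under (1). Remove these vectors. Every line through the origin contains $O(Q/Y^4)$ of the remaining ones.

Fix a primitive $\xi$ with $\|\xi\|\le Y$ and $\xi_3\ge0$. There are $O(Y^3)$ choices, so we may allow $O(Q/Y^4)$ exceptions for each. Write $\psi=\psi_\xi$. For $v\in\Omega\cap\xi^\perp$ and $x=a/q$, we have $q\psi(x)+\xi_3\Delta(v)=0$. Hence
$$|\psi(x)|\le\xi_3\delta/q.\tag{5.2}$$

If $\xi_3=0$, this determines $x$. The vectors then lie in a symmetric convex subset of $\xi^\perp$ of area $O(\delta Q)$. Either they lie on one line through the origin, or (L1) applies. In both cases there are $O(Q/Y^4)$ of them.

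Let $\xi_3\ge1$. The pairs $(q,a)$ coming from $\xi^\perp\cap\mathbb Z^3$ form a sublattice of $\mathbb Z^2$ of index $\xi_3$. Split $I$ into at most two closed intervals on which $\psi$ is monotone. Work on one of them, and let $x_1$ minimize $|\psi|$ there. Then
$$\xi_3|x-x_1|^2\ll|\psi(x)-\psi(x_1)|\le2\xi_3\delta/q.$$
Thus $|a-qx_1|\ll\kappa^{1/2}$, and $(q,a)$ lies in a symmetric parallelogram of area $O(\kappa^{1/2}Q)$. By the same alternative, there are $O(\kappa^{1/2}Q/\xi_3+Q/Y^4)$ vectors. This deals with close lines.

Suppose finally that $\xi$ is not close. Then $|\psi'|\gg Q^{-1/4}$ at every point of $I$ where $|\psi|\le Y\delta$. Otherwise there would be a nearby critical point in $J$ at which $|\psi|\le Q^{-1/2}$. This lower bound holds on the whole segment from $x_1$ to $x$, so (5.2) gives
$$|a-qx_1|\ll\xi_3\delta Q^{1/4}.$$
The number of vectors is then $O(\delta Q^{5/4}+Q/Y^4)=O(Q/Y^4)$. ∎

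### 5.2. The critical distance

*Proof of Theorem 1.2.* Fix $\kappa$ and $D_0$, and let $Q\to\infty$. Eventually every close point with $q<D_0$ lies exactly on the graph, and every close line with $\xi_3<D_0$ is exactly tangent to it over $J$. Let $\mathcal E\subset\mathbb R^3$ be the finite union of the corresponding lines $\mathbb Rv$ and planes $\xi^\perp$. All its integer vectors are special for large $Q$.

By Theorem 1.3, Lemma 5.1 and (5.1),
$$N(Q,\kappa/Q)=|I|\kappa Q+|\Omega\cap\mathcal E|+O_\kappa(QD_0^{-c_2})+o(Q).\tag{5.3}$$

The line through the origin corresponding to $P\in\mathcal P$ contributes $Q/q_P+O(1)$. By strict convexity, a tangent meets the graph only at its point of contact. So for large $Q$, a tangent with contact point outside $I$ contributes nothing, and two different tangents share no vector of $\Omega$.

Now fix $\ell\in\mathcal T$, with primitive equation $\xi$. For an integer vector $v\in\xi^\perp$ put $t=q/Q$ and $z=a-qx_\ell$. On $\Omega$ we have $z=O_\kappa(1)$, so the vectors with $q\le Q^{1/2}$ are negligible. For the others,
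$$|\Delta(v)|=\frac{f''(x_\ell)z^2}{2q}\big(1+O_\kappa(Q^{-1/2})\big).$$
Up to a boundary error tending to zero, we are therefore counting the points $(t,z)$ with
$$0<t\le1,\qquad z^2<\xi_3^2\theta_\ell^2\,t.\tag{5.4}$$
If $x_\ell$ is an endpoint of $I$, only one sign of $z$ is allowed. This halves the two counts below.

Suppose $x_\ell$ is irrational. The pairs $(q,a)$ range over a lattice of index $|\xi_3|$, so by Weyl's theorem the points $(t,z)$ equidistribute with density $Q/|\xi_3|$. The region (5.4) has area $\frac43|\xi_3|\theta_\ell$. The count is $\frac43\theta_\ell Q+o(Q)$.

Suppose $\ell$ touches the graph at $P\in\mathcal P$. The primitive vector of $P$ can be completed to a basis of $\xi^\perp\cap\mathbb Z^3$. Hence $z$ takes the values $j|\xi_3|/q_P$ with $j\in\mathbb Z$, and for each $j$ the coordinate $q$ runs through one residue class modulo $q_P$. The value $j=0$ gives the multiples of the primitive vector of $P$, counted above. Each $j\ne0$ gives
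$$\frac Q{q_P}\Big(1-\frac{j^2}{q_P^2\theta_\ell^2}\Big)_++o(Q)$$
vectors, and only boundedly many $j$ occur.

Thus $|\Omega\cap\mathcal E|/Q$ converges to a partial sum of the two series in the theorem. These partial sums exhaust the series as $D_0\to\infty$, and (5.3) finishes the proof. ∎

### 5.3. The corollaries

*Proof of Corollary 1.4.* For $\delta\le Q^{-1+c\sigma}$, Theorem 1.3, Lemma 5.1 and (5.1) give
$$N(Q,\delta)=|I|\delta Q^2+O\big(\delta^{1/2}Q^{3/2}+Q\big).$$
For larger $\delta$, the error in Theorem 1.1 is $o(\delta Q^2)$. This proves (1).

For (2), let $G$ be an integral form, irreducible over $\mathbb Q$ and of degree $n$, that vanishes on $\gamma(U)$. For an integer vector $v$ with $q\ge1$ and $a/q\in J$, the number $\Delta(v)$ is a non-zero root of the polynomial $z\mapsto G(q,a,b-z)$. This polynomial is non-zero, and its coefficients are integers of size $O(\|v\|^n)$. Hence $|\Delta(v)|\gg\|v\|^{-n}$.

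The same reasoning applies to the dual curve, which is also defined over $\mathbb Q$. So for small $\sigma$ and large $Q$ there are no close points and no close lines. Lemma 5.1 gives $N=N_\sigma+O(Q^{1-\sigma})$, and (2) follows from Theorem 1.3. ∎

*Proof of Corollary 1.5.* By Bézout's theorem, no arc of $G=0$ lies in a line or a conic. We can therefore choose an arc $\gamma(I)$ in $\mathcal O$ that satisfies both conditions and on which $\partial G/\partial b\ne0$. Near this arc, $|G(v)|\asymp q^{n-1}|\Delta(v)|$.

Put $c_3=c\sigma_0/2$ and $\delta=Q^{-1-c_3}$. Theorem 1.3 gives $N_{\sigma_0}(Q,2\delta)>N_{\sigma_0}(Q,\delta)$ for large $Q$. Passing to primitive parts, we find a primitive $v$ with $a/q\in I$ and
$$0<|\Delta(v)|<2Q^{-1-c_3}\le2q^{-1-c_3}.$$
As $Q\to\infty$, this produces infinitely many distinct vectors. They satisfy $0<|G(v)|\ll\|v\|^{n-2-c_3}$, so any $c'<c_3$ will do. ∎
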